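\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thm2}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\ov}[1]{{\overline{#1}}}
\newcommand{\wh}[1]{{\widehat{#1}}}
\newcommand{\Qla}{{\overline{\mathbb{Q}}_\ell}}
\newcommand{\Fla}{{\overline{\mathbb{F}}_\ell}}
\newcommand{\LG}{{{}^LG}}
\newcommand{\LM}{{{}^LM}}
\newcommand{\Bun}{{\operatorname{Bun}}}
\newcommand{\Par}{{\operatorname{Par}}}
\newcommand{\Eis}{{\operatorname{Eis}}}
\newcommand{\CT}{{\operatorname{CT}}}
\newcommand{\Hck}{{\operatorname{Hck}}}
\newcommand{\Div}{{\operatorname{Div}}}
\newcommand{\Hom}{{\operatorname{Hom}}}
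\newcommand{\RHom}{{\operatorname{RHom}}}
\newcommand{\End}{{\operatorname{End}}}
\newcommand{\Ind}{{\operatorname{Ind}}}
\newcommand{\Lie}{{\operatorname{Lie}}}
\newcommand{\EP}{{\operatorname{EP}}}
\newcommand{\bas}{{\operatorname{bas}}}
\newcommand{\ssi}{{\operatorname{ss}}}
\newcommand{\can}{{\operatorname{can}}}
\newcommand{\id}{{\operatorname{id}}}

\title[Cleanness at parameters of Langlands--Shahidi type]{Cleanness of sheaves on $\Bun_G$ at parameters of Langlands--Shahidi type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the category of sheaves on $\Bun_G$ splits along the Harder--Narasimhan stratification after localization at an $L$-parameter of Langlands--Shahidi type. The result holds for every quasi-split $p$-adic group, with rational, integral and modular coefficients. It settles the cleanness conjecture of Hansen and the decomposition conjectured by Hamann and Lee. The main technical ingredients are a reduction of geometric Eisenstein series to maximal parabolic subgroups and a commutation relation between a Lefschetz operator and Hecke operators.
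\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fargues and Scholze \cite{FS21} placed the smooth representations of a $p$-adic group inside a category of sheaves on the moduli stack of bundles over the Fargues--Fontaine curve, and made the stack of $L$-parameters act on this category. The category is glued from categories of representations, and the gluing is hard to compute. It is expected to disappear over a large open set of $L$-parameters.

Let us recall the precise expectation. Let $E$ be a finite extension of $\mathbb{Q}_p$ and let $G$ be a quasi-split connected reductive group over $E$. Let $\Lambda$ be $\Qla$ or $\Fla$ with $\ell\neq p$. In the latter case we assume that $\ell$ does not divide the order of $\pi_0(Z(G))$, so that the spectral action is available. Each $b\in B(G)$ gives a stratum $i_b\colon\Bun_G^b\hookrightarrow\Bun_G$, whose sheaves are complexes of smooth representations of $G_b(E)$. There are three ways to extend such a sheaf to $\Bun_G$, related by natural maps
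\[
i_{b\sharp}\to i_{b!}\to i_{b*}.
\]
Here, $i_{b\sharp}$ is the left adjoint of $i_b^*$. A semisimple $L$-parameter $\varphi$ comes from a supercuspidal parameter $\varphi_M$ of a Levi subgroup $M$, called its cuspidal support. It is of \emph{Langlands--Shahidi type} if
\[
R\Gamma(W_E,(\wh{\mathfrak{g}}/\wh{\mathfrak{m}})\circ\varphi_M)=0 .
\]
Over $\Qla$, these are the generous parameters of \cite{Han24} (see \cite[Section 1]{Cas26}). Hansen conjectured that the three extensions agree on representations with generous parameters \cite[Conjecture 2.1.8 (ii)]{Han24}. Hamann and Lee conjectured the same over $\Fla$, together with a decomposition of the localized category indexed by the image $B(G)_M$ of $B(M)_\bas$ in $B(G)$ \cite[Conjecture 6.4]{HL23}.

In this paper, we prove these statements. The subscript $\varphi$ denotes the subcategory on which every excursion operator not vanishing at $\varphi$ acts invertibly.

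\begin{thm2}\textup{(Theorem \ref{thm:main})}\label{thm2:main}
Let $\varphi$ be of Langlands--Shahidi type with cuspidal support $M$. For every $b\in B(G)$ and every $A\in\cl{D}(G_b(E),\Lambda)_\varphi$, the maps $i_{b\sharp}A\to i_{b!}A\to i_{b*}A$ are isomorphisms. Moreover,
\[
\cl{D}(\Bun_G,\Lambda)_\varphi\cong\prod_{b\in B(G)_M}\cl{D}(G_b(E),\Lambda)_\varphi .
\]
\end{thm2}

We prove it over a Zariski neighborhood of $\varphi$, and with integral coefficients in the modular case. For $\GL_n$, Theorem \ref{thm2:main} is due to Zou \cite[Theorems 8.1 and 8.6]{Zou25}. For toral parameters, Hamann \cite{Ham22} and Hamann--Lee \cite{HL23} obtained such a decomposition under a regularity condition, assuming that the Fargues--Scholze correspondence agrees with a well-behaved classical correspondence. The recent paper \cite{Cas26} records Hansen's conjecture as known for $\GL_n$. Our proof uses no classical correspondence and no regularity condition. The conjecture of Hamann and Lee also predicts a $t$-exactness property of Hecke operators, which we do not treat.

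Theorem \ref{thm2:main} has the following consequence for rational and modular representations.

\begin{thm2}\textup{(Corollary \ref{cor:rep})}
Let $b\in B(G)_\bas$ and let $\rho$ be an irreducible $\Lambda$-representation of $G_b(E)$ whose Fargues--Scholze parameter $\varphi$ is of Langlands--Shahidi type with cuspidal support $M$. Then, $\rho$ is a quotient of a representation parabolically induced from an irreducible representation of an inner form of $M$. If the centralizer of $\varphi$ lies in $\wh{M}$, this induced representation is irreducible.
\end{thm2}

Let us comment on the proof. Takaya \cite[Proposition 2.1]{Tak24}, and independently Hamann, Hansen and Scholze \cite{HHS24}, observed that geometric Eisenstein series can be built up from maximal parabolic subgroups, where they are given on each basic stratum by $i_{b\sharp}$, by $i_{b!}$ or by a parabolic induction. They used this induction principle to prove second adjointness. We use it to turn cleanness into the statement that $\Eis_P$ does not depend on $P$, and to reduce that statement to maximal parabolic subgroups.

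For a maximal parabolic subgroup, the three cases are related by translation functors, which exist over the locus of Langlands--Shahidi type. In characteristic $0$, we construct a central operator $D$ by integrating a Lefschetz operator over $\Div^1$. It measures the slope of a stratum and is shifted by translation. Thus, it separates the strata, and together with the trace formula of \cite{HKW22} it excludes supercuspidal obstructions. For integral coefficients, we translate the map $i_{b\sharp}\to i_{b!}$ into a map between two parabolic inductions. The latter is an isomorphism in codimension one, hence everywhere.

\subsection{The structure of the paper}
In Section \ref{sec:trans}, we construct the translation functors and the operator $D$. In Section \ref{sec:clean}, we treat maximal Levi subgroups and then deduce the general case.

\subsection*{Notation}
The residue field of $E$ has $q$ elements, $\varpi$ is a uniformizer, $\Gamma$ is the absolute Galois group and $W_E$ is the Weil group. From now on, $\Lambda$ is $\Qla$ or the ring of integers of $\mathbb{Q}_\ell(\sqrt{q})$, unless stated otherwise. In the second case, we assume $\ell\nmid\lvert\pi_0(Z(G))\rvert$. This condition is inherited by Levi subgroups. Statements over $\Fla$ follow by restriction of scalars.

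As in \cite{HHS24}, we use the six-functor formalism obtained from \cite{Sch25} by $\ell$-adic realization. It satisfies excision and agrees with $\cl{D}_{\mathrm{lis}}$ on $\Bun_G$. On local Hecke stacks we only meet objects built from the Satake sheaves $\cl{S}_V$, whose morphisms are those of the $\ell$-adic theory. The stack of $L$-parameters over $\Lambda$ is $\Par_G$ and its coarse moduli space is $\Par_G^\ssi$. The spectral action of a vector bundle $\cl{V}$ on $\Par_G$ is denoted by $T_{\cl{V}}$ \cite[Theorem X.0.1]{FS21}. Over $\Qla$, a sheaf is \emph{finite} if it is compact and its stalks have finite length. Morphism spaces between finite sheaves are finite-dimensional, and Hecke operators preserve finite sheaves.

\section{Translation functors}\label{sec:trans}

\subsection{Parameters of Langlands--Shahidi type}
In this section, we describe $\Par_G$ near a parameter of Langlands--Shahidi type.

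Let $M$ be a Levi subgroup of $G$, let $A_M$ be its split center and let $\wh{A}$ be the maximal subtorus of $Z(\wh{M})^\Gamma$. The centralizer of $\wh{A}$ in $\LG$ is $\LM$. We put $W(M)=N_{\wh{G}}(\wh{A})/\wh{M}$ and identify $X^*(\wh{A})_{\mathbb{Q}}$ with $X_*(A_M)_{\mathbb{Q}}$. A parameter of $M$ is supercuspidal if it does not factor through a proper parabolic subgroup. For a semisimple parameter of $M$, this means that $\wh{A}$ is a maximal torus of its centralizer in $\wh{M}$, or equivalently in $\wh{G}$. In particular, cuspidal supports are unique up to conjugacy. Let $\pi\colon\Par_M\to\Par_G$ be the natural map. The induced map of coarse spaces is finite \cite[Section 2]{DHKM24}.

\begin{defi}
An open subset $U\subset\Par_G^\ssi$ is \emph{of type $M$} if it is a principal open subset of a finite union of connected components, and all its geometric points are of Langlands--Shahidi type with cuspidal support $M$. Its preimages are denoted by $\Par_{G,U}$ and $\Par_{M,U}$.
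\end{defi}

\begin{lem}\label{lem:spec}
Every parameter of Langlands--Shahidi type with cuspidal support $M$ has a neighborhood of type $M$. If $U$ is of type $M$, the following hold.
\begin{enumerate}
\item All points of $\Par_{M,U}$ are supercuspidal, and $\pi\colon\Par_{M,U}\to\Par_{G,U}$ is a $W(M)$-torsor.
\item Vector bundles on $\Par_{G,U}$ and $\Par_{M,U}$ are projective among quasi-coherent sheaves. Every vector bundle on $\Par_{G,U}$ is a direct summand of $V\otimes\cl{O}$ for a tilting module $V$ of $\wh{G}$.
\end{enumerate}
\end{lem}
\begin{proof}
The supercuspidal parameters with $R\Gamma(W_E,\wh{\mathfrak{g}}/\wh{\mathfrak{m}})=0$ form an open substack of $\Par_M$. On it, $\pi$ is \'etale by the description of cotangent complexes in \cite[Corollary VIII.2.3]{FS21}, so its image is open. The complement of this image has closed image in $\Par_G^\ssi$. The latter misses a given $\varphi$ of Langlands--Shahidi type with cuspidal support $M$, since $\varphi$ is the unique closed point of its fiber. This gives the required neighborhood.

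Let $U$ be of type $M$ and let $\psi$ be a geometric point of $\Par_{M,U}$. The torus $\wh{A}$ is maximal in the centralizer of $\psi^\ssi$, so $\psi^\ssi$ is supercuspidal and $\psi=\psi^\ssi$. Thus, $\pi$ is \'etale over $U$. Its image is open and contains the semisimple parameters, so it is surjective. Let $S\subset\wh{G}$ be the scheme-theoretic centralizer of $\psi$. We have $\Lie(S)\subset\wh{\mathfrak{m}}$, so $\wh{A}$ is central in $S_{\mathrm{red}}^\circ$ and is its only maximal torus. If $g^{-1}\psi g$ factors through $\LM$, then $g\wh{A}g^{-1}\subset S$, so $g$ normalizes $\wh{A}$. Hence $W(M)$ acts simply transitively on the geometric fibers of $\pi$, which proves (1).

We claim that $S$ is linearly reductive. Only characteristic $\ell$ needs an argument. Let $x$ be a unipotent element of $S$ or a nilpotent element of $\Lie(S)$. The optimal destabilizing parabolic subgroup of $x$ \cite{Kem78} is normalized by $\psi(W_E)$. Since $\psi$ is semisimple, this parabolic subgroup is defined by a cocharacter $\gamma$ commuting with $\psi$. Then, $\gamma$ takes values in $\wh{A}$ and contracts $x$ to the origin. In the unipotent case, it follows that $x\in S^\circ_{\mathrm{red}}$. In both cases $\wh{A}$ fixes $x$, so $x$ is trivial. Thus, $\pi_0(S)$ has order prime to $\ell$ and $S$ contains no $\alpha_\ell$. The claim follows from \cite[IV, \S3, 3.6--3.7]{DG70}.

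An adequate moduli space is good if the closed points have linearly reductive stabilizers \cite{AHR19}. Hence taking global sections is exact on $\Par_{G,U}$, and on its finite cover $\Par_{M,U}$. Vector bundles are therefore projective. A vector bundle on $\Par_{G,U}$ is a quotient, hence a summand, of some $V\otimes\cl{O}$. Since $V$ is quasi-isomorphic to a bounded complex of tilting modules, projectivity shows that $V$ may be taken to be tilting.
\end{proof}

In particular, for a nowhere vanishing vector bundle $\cl{V}$ on either stack, the evaluation map $\cl{V}^\vee\otimes\cl{V}\to\cl{O}$ splits. We fix $U$ of type $M$ for the rest of the paper.

\subsection{Geometric Eisenstein series}
In this section, we recall the normalized functors $\Eis_P=\mathfrak{p}_!(\mathfrak{q}^*(-)\otimes\mathrm{IC}_{\Bun_P})$ of \cite{HI24,HHS24} and compare them with the spectral action.

We normalize the equivalence $\cl{D}(\Bun_G^b,\Lambda)\cong\cl{D}(G_b(E),\Lambda)$ by the usual shift and modulus twist. Then, excursion operators act on a stratum through the corresponding Levi subgroup \cite[Theorem IX.7.2]{FS21}. Let $P$ be a parabolic subgroup with Levi subgroup $M$, let $b\in B(M)_\bas$ and let $A$ be a sheaf on $\Bun_M^b$. By \cite[Lemma 2.9]{Tak24} and \cite[Corollary 2.2.5]{HHS24},
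\begin{equation}\label{eq:tri}
\Eis_P(A)=\begin{cases}
i_{b\sharp}A & \text{if $\nu_b$ is strictly $P$-dominant,}\\
i_{b!}\Ind_{P_b}^{G_b}A & \text{if $\nu_b$ is central in $G$,}\\
i_{b!}A & \text{if $\nu_b$ is strictly $P$-codominant.}
\end{cases}
\end{equation}
Here, $\Ind$ is normalized induction. The functors $\Eis_P$ are associative and commute with colimits. Over $\Qla$, they preserve finite sheaves \cite[Theorem 1.2.1]{HHS24}.

Let $\cl{C}\subset\cl{D}(\Bun_G,\Lambda)$ and $\cl{D}\subset\cl{D}(\Bun_M,\Lambda)$ be the localizations over $U$. Their analogues on strata are denoted by $\cl{C}_b$ and $\cl{D}_b$. By \cite[Theorem 2]{Tak24}, $\Eis_P$ sends $\cl{D}$ to $\cl{C}$. By Lemma \ref{lem:spec} (1), objects of $\cl{D}$ are supported on basic strata and are cuspidal there, so $\cl{D}=\prod_{b\in B(M)_\bas}\cl{D}_b$. An object of $\cl{D}_b$ in degree $0$ is called a representation. The localizations of $\text{c-}\Ind_K^{M_b(E)}\Lambda$ over $U$, for open pro-$p$ subgroups $K$, are projective generators. We call them \emph{standard projectives}, and use the same term in $\cl{C}_b$.

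The next result is a form of \cite[Conjecture 1.5.2]{Han24}. It is the analogue of a filtration in \cite{BG02}, and such a compatibility is announced in \cite{HHS24}. We include a proof since we need its functoriality. For a kernel $\cl{K}$ on the local Hecke stack of $G$ over $(\Div^1)^I$, let $\CT(\cl{K})=\bigoplus_{\nu}\CT(\cl{K})_\nu$ be its normalized constant term, graded by the total degree $\nu\in X^*(\wh{A})$. We have $\CT(\cl{S}_V)_\nu=\cl{S}_{V_\nu}$, where $V_\nu$ is the weight space of $\wh{A}$, compatibly with fusion \cite[Propositions VI.7.13 and VI.9.6]{FS21}.

\begin{prop}\label{prop:fil}
The functor $T_{\cl{K}}\Eis_P$ has a finite filtration with graded pieces $\Eis_PT_{\CT(\cl{K})_\nu}$. It is functorial in $\cl{K}$ and compatible with pullback along diagonals in $(\Div^1)^I$. For a convolution $\cl{K}*\cl{K}'$, it is refined by a filtration with graded pieces $\Eis_PT_{\CT(\cl{K})_\nu}T_{\CT(\cl{K}')_{\nu'}}$.
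\end{prop}
\begin{proof}
By base change, $T_{\cl{K}}\Eis_P$ is given by a kernel on $\Bun_P\times_{\Bun_G}\Hck_G$. This stack classifies modifications of $G$-bundles together with a $P$-reduction of the source. The semi-infinite stratification \cite[Section VI.3]{FS21} decomposes it into the stacks $\Hck_P^\nu$ of modifications of $P$-bundles of total degree $\nu$. Excision gives the filtration, after choosing an additive total order refining the closure relations.

Consider the map $\Hck_P^\nu\to\Hck_M^\nu\times_{\Bun_M}\Bun_P$ which remembers the modification of $M$-bundles and the target $P$-bundle. By Beauville--Laszlo gluing, it is a base change of the local map defining the constant term. Thus, the graded piece is $\Eis_P$ applied to the operator attached to the unnormalized constant term, twisted by the ratio of the two pullbacks of $\mathrm{IC}_{\Bun_P}$. By local class field theory, this ratio is the shift and Tate twist that normalize the constant term; compare \cite[Section IX.7.1]{FS21}. The construction is functorial in $\cl{K}$ and commutes with base change in the legs. For a convolution, we also stratify by the degree of the intermediate $P$-bundle.
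\end{proof}

\begin{cor}\label{cor:fil}
For a vector bundle $\cl{V}$ on $\Par_{G,U}$, the functor $T_{\cl{V}}\Eis_P\colon\cl{D}\to\cl{C}$ has a finite filtration with graded pieces $\Eis_PT_{(\pi^*\cl{V})_\nu}$. Up to homotopy, it is functorial in $\cl{V}$ and compatible with tensor products.
\end{cor}
\begin{proof}
Let $V$ and $V'$ be tilting modules. By \cite[Theorem VIII.5.1]{FS21}, the module $\Hom(V\otimes\cl{O},V'\otimes\cl{O})$ on $\Par_G$ is the colimit of the modules $\Hom_{\wh{G}}(V,V'\otimes\cl{O}(\wh{G}^n))$ over maps from free groups $F_n$ to a discretization of $W_E$. By construction of the spectral action, an element of such a module acts as an excursion operator with one additional leg. That is, one creates legs by a map of representations, acts on them by elements of $W_E$, and annihilates them. By Proposition \ref{prop:fil}, each step is filtered and induces the corresponding step for $M$ on graded pieces. The relations in the colimit follow from the compatibility with diagonals, so they hold for the filtered maps. We now localize over $U$ and split idempotents, using Lemma \ref{lem:spec} (2).
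\end{proof}

\subsection{Translation}
In this section, we lift $\Eis_P$ to a category on which vector bundles on $\Par_{M,U}$ act.

Put $\cl{A}=\pi_*\cl{O}$ and let $\cl{C}'$ be the category of $\cl{A}$-modules in $\cl{C}$. There are adjoint functors $\pi^*\colon\cl{C}\to\cl{C}'$ and $\pi_*\colon\cl{C}'\to\cl{C}$, with $\pi_*\pi^*=T_{\cl{A}}$ and $\pi^*\pi_*=\bigoplus_{w\in W(M)}w^*$. Both are faithful on homotopy categories. A vector bundle $\cl{W}$ on $\Par_{M,U}$ acts on $\cl{C}'$ by $X\mapsto\cl{W}\cdot X$. Since $\cl{A}$ is separable, the homotopy category of $\cl{C}'$ is the category of $\cl{A}$-modules in the homotopy category of $\cl{C}$ (see \cite{Bal11}). Moreover, $\Hom_{\cl{C}'}(X,Y)$ is a retract of $\Hom_{\cl{C}}(\pi_*X,\pi_*Y)$, compatibly with composition by morphisms of $\cl{C}'$.

The bundle $\pi^*\cl{A}=\bigoplus_w\cl{O}$ has weight zero. Hence Corollary \ref{cor:fil} gives
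\begin{equation}\label{eq:A}
T_{\cl{A}}\Eis_P(A)\cong\bigoplus_{w\in W(M)}\Eis_P(A).
\end{equation}
The projection to the factor $w=1$ makes $\Eis_P(A)$ an $\cl{A}$-module, denoted by $\Eis'_P(A)\in\cl{C}'$.

\begin{lem}\label{lem:trans}
If $\cl{W}$ has a single $\wh{A}$-weight, then $\pi_*(\cl{W}\cdot\Eis_P'(A))\cong\Eis_P(T_{\cl{W}}A)$, naturally in $A$.
\end{lem}
\begin{proof}
The left-hand side is the image of the separability idempotent of $\cl{A}\otimes\cl{A}$, acting on $T_{\pi_*\cl{W}}\Eis_P(A)$ through the two module structures. By Corollary \ref{cor:fil}, this endomorphism is filtered. On graded pieces, it is induced by the projector of $\pi^*\pi_*\cl{W}=\bigoplus_ww^*\cl{W}$ onto $\cl{W}$. Thus, its image has a filtration whose only nonzero graded piece is $\Eis_P(T_{\cl{W}}A)$.
\end{proof}

Each $\mu\in X_*(A_M)$ is a character of $\LM$, and gives a line bundle $t_\mu$. The operator $T_{t_\mu}$ on $\cl{D}$ is the pullback along a central modification, so it is a $t$-exact equivalence. When $M\neq G$, we fix $\lambda\in X_*(A_M)$ in the coroot lattice of $G$ with centralizer $M$, and put $t=t_\lambda$.

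Let $\Xi=\{\mu(\varpi)\mid\mu\in X_*(A_M)\}$ and $R=\Lambda[\Xi]$. Standard projectives of $\cl{D}_b$ are flat over $R$. By compatibility with central characters \cite[Section IX.6]{FS21}, $R$ acts through a homomorphism $R\to\cl{O}(\Par_M)$, given by evaluating the characters $\mu$ at a Frobenius element.

\begin{lem}\label{lem:linear}
Suppose that $M$ is maximal and $\nu_b$ is strictly $P$-dominant. For every representation $A\in\cl{D}_b$, the natural map
\[
\can_A\colon\Eis_P(A)=i_{b\sharp}A\to i_{b!}A=\Eis_{\ov{P}}(A)
\]
is $\cl{A}$-linear.
\end{lem}
\begin{proof}
We may assume $W(M)=\{1,w\}$. We have $\Hom(i_{b\sharp}A,i_{b!}A)=\End(A)$. By \eqref{eq:A}, $T_{\cl{A}}(\can_A)$ is a $2\times2$ matrix over $\End(A)$, natural in $A$. It is enough to show that it is the identity matrix, and for this we may assume that $A$ is a standard projective.

Let $a\in\cl{O}(\Par_M)$ be the image of $\lambda(\varpi)$. Since $w\lambda=-\lambda$, we have $w(a)=\zeta a^{-1}$ for a root of unity $\zeta$. Hence $a-w(a)$ is injective on $A$. Our matrix commutes with multiplication by $a$ on $\cl{A}$, which is $\operatorname{diag}(a,w(a))$. So it is diagonal. It is also compatible with the trace $\cl{A}\to\cl{O}$, which induces the sum map on \eqref{eq:A}. So its diagonal entries are equal to $1$.
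\end{proof}

\subsection{A Lefschetz operator}\label{ssc:lef}
In this section, the coefficient ring is a $\Qla$-algebra and $M\neq G$. We construct a central operator on $\cl{C}'$ and compute how translation changes it.

Let $Q(\mu,\mu')=\sum_\alpha\langle\alpha,\mu\rangle\langle\alpha,\mu'\rangle$, where $\alpha$ runs over the roots of $G$. For $\mu\in X_*(A_M)$, let $\theta_\mu$ be the character $Q(\mu,-)$ of $M$. For $b\in B(M)_\bas$, let $s(b)=-\nu_b$ be the slope of $\cl{E}_b$, so that $\deg\theta_\mu(\cl{E}_b)=Q(\mu,s(b))$.

A line bundle $\cl{L}$ on the curve restricts to a line bundle $\cl{L}|_x$ on the universal divisor $x\in\Div^1$. The bundle $\cl{O}(1)|_x$ is defined by the unramified cocycle with value $\varpi^{\pm1}$. By local class field theory, its Chern class generates $H^2(W_E,\mathbb{Z}_\ell(1))$. We normalize the trace $\int\colon R\Gamma(W_E,\Lambda(1))[2]\to\Lambda$ so that $\int c_1(\cl{L}|_x)=\deg\cl{L}$.

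Let $V$ be the irreducible representation of $\LG$ with extremal weight $\lambda$. For $w\in W(M)$, the weight space $V_{w\lambda}$ is the character $w\lambda$ of $\LM$.

\begin{lem}\label{lem:L}
There is a map $L\colon\cl{S}_V\to\cl{S}_V(1)[2]$ on the local Hecke stack over $\Div^1$ with the following property. For every $P$ with Levi subgroup $M$ and every $w\in W(M)$, the map $\CT(L)_{w\lambda}$ is the cup product with $c_1(\theta_{w\lambda}(\cl{E})|_x)$, where $\cl{E}$ is the source $M$-bundle.
\end{lem}
\begin{proof}
On the open orbit, a modification defines a parabolic reduction of the fiber of the source bundle at $x$. The character $\theta_\lambda$ then defines a line bundle $\cl{L}_\lambda$ on this orbit. We look for $L$ extending the cup product with $c_1(\cl{L}_\lambda)$.

Over a geometric point of $\Div^1$, the groups $\Hom(\cl{S}_V,\cl{S}_V[n])$ agree with those on the Witt vector Hecke stack of the split form \cite[Corollary VI.6.7]{FS21}. The group $W_E$ acts on them through Frobenius and pinned automorphisms. They vanish for $n<0$, and for $n=1$ by semisimplicity of the Satake category. The determinant line bundle of the adjoint representation \cite{BS17} restricts to $\cl{L}_\lambda^{\pm1}$ on the open orbit. Its Chern class thus gives a $W_E$-invariant geometric extension. Since the group for $n=1$ vanishes and $W_E$ has cohomological dimension $2$, this extension descends to $\Div^1$. On the open orbit, the resulting map differs from $c_1(\cl{L}_\lambda)$ by a class in $H^2(W_E,\Lambda(1))$, which we subtract.

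The semi-infinite orbit of degree $w\lambda$ meets the support of $\cl{S}_V$ in an affine space inside the open orbit. Along the zero section of this affine space, $\cl{L}_\lambda$ is $\theta_{w\lambda}(\cl{E})|_x$. This proves the required property.
\end{proof}

The universal parameter acts on the summand $t\subset\pi^*V$ by a character $\chi\colon W_E\to\cl{O}(\Par_{M,U})^\times$. Let $X\in\cl{C}'$. We apply $L\colon T_V\to T_V(1)[2]$ to the $W_E$-equivariant object $\pi_*(X\otimes\chi^{-1})$, and take its component on the summand $Y=\pi_*(t\cdot X)$. The diagonal action of $W_E$ on this summand is trivial, so we obtain a map $Y\to Y\otimes R\Gamma(W_E,\Lambda(1))[2]$. Composing with $\int$ gives an endomorphism $D_X$ of $Y$. It is natural in $X$ and commutes with shifts.

\begin{prop}\label{prop:heis}
The map $D_X$ is $\cl{A}$-linear. Since $t$ is invertible, we may regard it as a natural endomorphism of $X\in\cl{C}'$. There is a sign $\epsilon$ such that
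\[
D_{\cl{W}\cdot X}=\cl{W}\cdot D_X+\epsilon\,Q(\lambda,\nu)
\]
for every vector bundle $\cl{W}$ on $\Par_{M,U}$ of weight $\nu$.
\end{prop}
\begin{proof}
Let $V'$ be a representation of $\LG$, and consider $\cl{S}=\cl{S}_{V\boxtimes V'}$ with legs $(x,y)$. It is the convolution of $\cl{S}_V$ and $\cl{S}_{V'}$ in either order. Thus, $L$ induces two maps $L^{(1)},L^{(2)}\colon\cl{S}\to\cl{S}(1)[2]$, in which the modification at $x$ is made first and second, respectively. They agree outside the diagonal $\Delta$. Since $\cl{S}$ is universally locally acyclic, $\Delta^!\cl{S}\cong\Delta^*\cl{S}(-1)[-2]$. Hence $L^{(2)}-L^{(1)}$ factors as
\begin{equation}\label{eq:omega}
\cl{S}\to\Delta_*\Delta^*\cl{S}\xrightarrow{\ \Omega\ }\Delta_*\Delta^*\cl{S}\cong\Delta_*\Delta^!\cl{S}(1)[2]\to\cl{S}(1)[2],
\end{equation}
where $\Omega$ is an endomorphism of the representation $V\otimes V'$.

Let $\Omega_\nu$ be the diagonal component of $\Omega$ on $V_\lambda\otimes V'_\nu$. To compute it, apply $\CT$ to \eqref{eq:omega}. Each $L^{(i)}$ preserves the filtration of $\CT(\cl{S})$ by the degree of its intermediate bundle. Both filtrations are split by $\CT(\cl{S})=\bigoplus_{\mu,\nu}\cl{S}_{V_\mu\boxtimes V'_\nu}$, as one sees outside the diagonal. By Lemma \ref{lem:L}, the diagonal components of $L^{(1)}$ and $L^{(2)}$ at $(\lambda,\nu)$ are $c_1(\theta_\lambda(\cl{E})|_x)$ and $c_1(\theta_\lambda(\cl{E}')|_x)$. Here, $\cl{E}'$ is a modification of $\cl{E}$ of degree $\nu$ at $y$. The line bundles $\theta_\lambda(\cl{E})$ and $\theta_\lambda(\cl{E}')$ differ by $\cl{O}(\pm Q(\lambda,\nu)y)$, so
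\[
[\Delta]\cup\Omega_\nu=\pm Q(\lambda,\nu)\,c_1(\cl{O}(y)|_x).
\]
Apply the fiber functor, fix a geometric point $y$ and integrate over $x$. We find that $\bigl(\int[\Delta]\bigr)\Omega_\nu$ is the scalar $\pm Q(\lambda,\nu)$, with a sign independent of $V'$ and $\nu$.

Now let $X\in\cl{C}'$. On $T_{V\boxtimes V'}\pi_*X$, the maps $L^{(1)}$ and $L^{(2)}$ are $T_{V'}(L_{\pi_*X})$ and $L_{T_{V'}\pi_*X}$. We project to the summand $t$ of the first leg, untwist by $\chi$, fix $y$ and integrate over $x$. Since $\Omega$ preserves $\wh{A}$-weights, we obtain
\begin{equation}\label{eq:comm}
D_{\pi^*V'\cdot X}-T_{V'}(D_X)=\bigoplus_\nu\epsilon\,Q(\lambda,\nu)
\end{equation}
on $\bigoplus_\nu\pi_*(t\cdot V'_\nu\cdot X)$.

Choose $V'$ such that $\cl{A}$ is a summand of $V'\otimes\cl{O}$. Since $\pi^*\cl{A}$ has weight zero, \eqref{eq:comm} gives $D_{\pi^*\cl{A}\cdot X}=T_{\cl{A}}(D_X)$. Naturality of $D$ for the action map $\pi^*\cl{A}\cdot X\to X$ shows that $D_X$ is $\cl{A}$-linear. Finally, any $\cl{W}$ is a summand of $\pi^*\pi_*\cl{W}$, hence of some $\pi^*V'$. The formula follows from \eqref{eq:comm}.
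\end{proof}

Let the coefficient ring be $\Qla$. We call $X\in\cl{C}'$ finite if $\pi_*X$ is finite. Then, $D_X$ has a finite set of eigenvalues, called the \emph{spectrum} of $X$. By naturality, there are no nonzero morphisms of any degree between objects with disjoint spectra.

\begin{lem}\label{lem:eval}
Suppose that $M$ is maximal, and let $\sigma\in\cl{D}_b$ be an irreducible $\Qla$-representation. For either parabolic subgroup $P$ with Levi subgroup $M$, the spectrum of $\pi^*\Eis_P(\sigma)$ is contained in $\{\pm Q(\lambda,s(b))\}$.
\end{lem}
\begin{proof}
Let $B$ be the local ring of $\Qla[z]$ at $z=1$ and let $F=\Qla(z)$. Put $\sigma_B=\sigma\otimes z^{\operatorname{val}\theta_\lambda}$ and $X_B=\Eis_P(\sigma_B)$. It is enough to show that $D^2=Q(\lambda,s(b))^2$ in
\[
\End(\pi^*X_B)=\Hom(X_B,T_{\cl{A}}X_B)\cong\End(X_B)^{\oplus\lvert W(M)\rvert}.
\]
By \eqref{eq:tri}, $\End(X_B)$ is the endomorphism ring of $\sigma_B$ or of its parabolic induction. It is torsion-free over $B$, so we may extend scalars to $F$.

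The graded pieces of $T_VX_F$ are $\Eis_P(T_{V_\nu}\sigma_F)$. The Frobenius eigenvalues on the piece of degree $\nu$ lie in $\Qla^\times z^{\pm Q(\lambda,\nu)}$, for a fixed sign. As $M$ is maximal, these sets are disjoint for the distinct weights $\nu$ of $V$. Hence the filtration splits $W_E$-equivariantly, and $\pi_*(t\cdot\pi^*X_F)$ is the sum of the pieces of degrees $w\lambda$ for $w\in W(M)$.

On each of these pieces, $W_E$ acts by a character. They have no negative self-extensions by \eqref{eq:tri}, so untwisting by this character is unambiguous. By Proposition \ref{prop:fil} and Lemma \ref{lem:L}, $L$ induces on the piece of degree $w\lambda$ the cup product with $c_1(\theta_{w\lambda}(\cl{E}_b)|_x)$. Thus, $D$ acts there by $\deg\theta_{w\lambda}(\cl{E}_b)=\pm Q(\lambda,s(b))$.
\end{proof}

\section{Cleanness}\label{sec:clean}

\subsection{Supercuspidal representations}
In this section, we take $\Lambda=\Qla$ and exclude supercuspidal objects from $\cl{C}'$. The point is that their translates would span too large a space of elliptic characters.

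\begin{prop}\label{prop:nosc}
Suppose that $M\neq G$. Let $X\in\cl{C}'$ be a finite object such that $\pi_*X$ is supported on basic strata and has supercuspidal cohomology. Then, $X=0$.
\end{prop}
\begin{proof}
Suppose that $X\neq0$. We may assume that $X$ lies over one point of $U$ and is supported on one stratum $b$. Let $H$ be the simply connected cover of the derived group of $G_b$. Pullback along $\Bun_H\to\Bun_{G_b}\cong\Bun_G$ commutes with the Hecke operators attached to representations of $\wh{H}=\wh{G}_{\mathrm{ad}}$, by the proof of \cite[Theorem IX.6.1]{FS21}. After shrinking $U$, the torsor $\pi$ and the line bundle $t$ come from their analogues for $\wh{H}$. We pull back $L$ and \eqref{eq:omega} to the Hecke stacks of $H$, so Proposition \ref{prop:heis} holds on $\Bun_H$. The pullback of $X$ is nonzero and satisfies the same hypotheses. From now on, we work on $\Bun_H$, whose only basic stratum is $b=1$.

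Supercuspidal representations of $H(E)$ are projective and injective. Hence, for every homogeneous $f\in\End^*(X)$, there is $g\in\End^*(\pi_*X)$ with $fgf=f$. By separability, we may take $g\in\End^*(X)$. So the finite-dimensional graded algebra $\End^*(X)$ is graded semisimple. Replacing $X$ by a summand, we may assume that $\End^*(X)=\Qla$.

Put $Y_N=\pi_*(t^N\cdot X)$, and let $\langle-,-\rangle$ be the Euler characteristic of $\RHom$. We have
\[
\RHom(Y_N,Y_{N'})=\bigoplus_{w\in W(M)}\RHom_{\cl{C}'}(w^*t^N\cdot w^*X,\ t^{N'}\cdot X).
\]
For $w\neq1$, we have $Q(\lambda,w\lambda)<Q(\lambda,\lambda)$. By Proposition \ref{prop:heis}, if $N'\geq N\gg0$, the two arguments have disjoint spectra unless $w=1$ and $N=N'$. Thus, $\langle Y_N,Y_{N'}\rangle=\delta_{N,N'}$ in this range. Let $\cl{K}$ be the Grothendieck group of finite sheaves on $\Bun_H$, tensored with $\Qla$, modulo the left kernel of $\langle-,-\rangle$. The classes of $Y_N$ for $N\gg0$ are linearly independent in $\cl{K}$.

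On the other hand, $t$ is integral over the representation ring $R(\wh{H})$. So the classes of $Y_N$ for $N\geq0$ lie in a finitely generated $R(\wh{H})$-submodule of $\cl{K}$. To reach a contradiction, we show that $R(\wh{H})\otimes\Qla$ acts on $\cl{K}$ through a finite-dimensional quotient.

If $b'$ is not basic, the center of $H_{b'}(E)$ is not compact. The Euler--Poincar\'e pairing of a finite length representation of $H_{b'}(E)$ with an admissible one then vanishes, since it is constant under unramified twists and is generically zero. By excision, it follows that
\[
\langle Y,Y'\rangle=\EP_{H(E)}(i_1^*Y,i_1^*Y')
\]
whenever $Y$ is finite and $Y'$ is universally locally acyclic. For finite length representations, this pairing depends only on the characters on the regular elliptic set \cite[Section III.4]{SS97}.

Let $\rho$ be a finite length representation of $H(E)$ and let $V'$ be a representation of $\wh{H}$. Let $g$ be a strongly regular elliptic element with centralizer $T$. By \cite[Proposition 6.4.5 and Theorem 6.5.2]{HKW22}, the character of $i_1^*T_{V'}i_{1*}\rho$ at $g$ is
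\[
\sum_{\mu\in X_*(T)}\dim V'[\mu]\cdot\Theta_\rho(g_\mu).
\]
Here, $g_\mu$ is the stable conjugate of $g$ whose invariant in $H^1(E,T)=X_*(T)_\Gamma$ is the class of $\mu$, up to a fixed sign. The finite group $X_*(T)_\Gamma$ is killed by the order $n$ of the automorphism group of the root system. Thus, the sum vanishes if $V'$ is a virtual representation whose character vanishes on the $n$-torsion of a maximal torus of $\wh{H}$. For such $V'$ and finite $Y,Y'$, we get
\[
\langle T_{V'^\vee}Y,Y'\rangle=\langle T_{V'^\vee}Y,i_{1*}i_1^*Y'\rangle=\langle Y,T_{V'}i_{1*}i_1^*Y'\rangle=0.
\]
These $V'$ form an ideal of finite codimension, as required.
\end{proof}

\subsection{Maximal Levi subgroups}
In this section, $M$ is a maximal proper Levi subgroup, and $P$ and $\ov{P}$ are the two parabolic subgroups with Levi subgroup $M$. We first treat irreducible representations in characteristic $0$.

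\begin{lem}\label{lem:zero}
Let $\sigma\in\cl{D}_b$ be an irreducible $\Qla$-representation, where $\nu_b$ is strictly $P$-dominant. Then, $\can_\sigma$ is an isomorphism.
\end{lem}
\begin{proof}
Let $C$ be the cone of $\can_\sigma$. It is finite and is supported on the proper generalizations of $b$. By Lemma \ref{lem:linear}, it underlies an object of $\cl{C}'$. By Proposition \ref{prop:nosc}, it is enough to show that $C$ is supported on the basic stratum and is supercuspidal there.

Suppose not. Then, there is a stratum $b'\prec b$ and a nonzero map $i_{b'\sharp}\rho[n]\to C$, where either $b'$ is not basic and $\rho$ is irreducible, or $b'$ is basic and $\rho$ is properly induced from an irreducible representation. The parameter of $\rho$ lies in $U$ and factors through the corresponding proper Levi subgroup. Since $M$ is maximal, this Levi subgroup is conjugate to $M$. By \eqref{eq:tri}, $i_{b'\sharp}\rho$ is therefore $\Eis_P(\sigma')$ or $\Eis_{\ov{P}}(\sigma')$ for an irreducible $\sigma'\in\cl{D}_{b''}$, where $b''\in B(M)_\bas$ maps to $b'$.

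As $b'\prec b$, the Newton point of $b'$ has smaller length than that of $b$ modulo the center. Hence $\lvert Q(\lambda,s(b''))\rvert<\lvert Q(\lambda,s(b))\rvert$. By Lemma \ref{lem:eval}, $\pi^*i_{b'\sharp}\rho$ and $\pi^*C$ have disjoint spectra. This is a contradiction, since $\pi^*$ is faithful.
\end{proof}

Now, we allow integral coefficients.

\begin{prop}\label{prop:rank1}
For every $b\in B(M)_\bas$ and every representation $A\in\cl{D}_b$, we have $\Eis_P(A)\cong\Eis_{\ov{P}}(A)$.
\end{prop}
\begin{proof}
First, suppose that $\nu_b$ is central in $G$. The functor $T_t$ sends $\cl{D}_b$ to a stratum whose Newton point is not central. After exchanging $P$ and $\ov{P}$, we may assume that this Newton point is strictly $P$-dominant. By Lemma \ref{lem:linear}, $\can_{T_tA}$ is a morphism in $\cl{C}'$. By Lemma \ref{lem:trans}, its translate is a map
\[
J_A=\pi_*(t^{-1}\cdot\can_{T_tA})\colon\Ind_{P_b}^{G_b}A\to\Ind_{\ov{P}_b}^{G_b}A,
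\]
natural in $A$. It is nonzero if $A\neq0$, and it is an isomorphism if and only if $\can_{T_tA}$ is. Both inductions are exact and commute with direct sums. To show that $J_A$ is always an isomorphism, we may thus assume that $A=\Pi$ is a standard projective.

Put $Z=\cl{O}(\Par_{M,U})$. On the invariants of an open pro-$p$ subgroup of $G_b(E)$, the map $J_\Pi$ is a homomorphism $J\colon N\to N'$ of $Z$-modules. They are finitely generated over $Z$ by \cite{DHKM24} and flat over the regular ring $R$. For a maximal ideal $\mathfrak{q}$ of $Z[1/\ell]$, the representations $\Pi[1/\ell]/\mathfrak{q}^n$ have finite length. By Lemma \ref{lem:zero} and d\'evissage, $J$ is an isomorphism modulo $\mathfrak{q}^n$ for every $n$. Hence $J[1/\ell]$ is an isomorphism. This is enough when $\Lambda=\Qla$.

In the integral case, $J$ is injective and its cokernel is $\ell$-power torsion. Suppose that the cokernel is nonzero. Let $\mathfrak{q}$ be a minimal prime of its support and let $\mathfrak{r}\subset R$ be the prime below $\mathfrak{q}$. If $\mathfrak{r}$ had height at least $2$, then $N_{\mathfrak{q}}$ and $N'_{\mathfrak{q}}$ would have depth at least $2$ by flatness. The cokernel would then have positive depth at $\mathfrak{q}$, which is absurd. So $\mathfrak{r}$ is the generic point of the special fiber.

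Let $k$ be an algebraic closure of the residue field at $\mathfrak{q}$, and let $\sigma$ be an irreducible constituent of the finite length representation $\Pi\otimes_Zk$. It is cuspidal, and its central character is generic on $\Xi$. Hence it is the twist of a representation over $\Fla$ by a generic unramified character \cite[II.4]{Vig96}. By generic irreducibility \cite[Theorem 5.1]{Dat05} (see also \cite{DHKM24}), both parabolic inductions of $\sigma$ are irreducible. Since $J_\sigma\neq0$, it is an isomorphism. Thus, $J\otimes_Zk$ is surjective, contrary to the choice of $\mathfrak{q}$. This proves the proposition when $\nu_b$ is central.

Now, let $\nu_b$ be non-central. Choose a representation $\cl{W}$ of $\wh{M}$ with a central character such that $T_{\cl{W}}$ sends $\cl{D}_1$ to $\cl{D}_b$. Every $A\in\cl{D}_b$ is a retract of $T_{\cl{W}}T_{\cl{W}^\vee}A$ by Lemma \ref{lem:spec} (2). So the objects $T_{\cl{W}}\Pi$, for standard projectives $\Pi\in\cl{D}_1$, generate $\cl{D}_b$. We have just shown that $\can_{T_t\Pi}$ is an isomorphism in $\cl{C}'$. Translating it by $\cl{W}\otimes t^{-1}$ and using Lemma \ref{lem:trans}, we get
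\[
\Eis_P(T_{\cl{W}}\Pi)\cong\Eis_{\ov{P}}(T_{\cl{W}}\Pi).
\]
By \eqref{eq:tri}, $i_{b\sharp}T_{\cl{W}}\Pi$ is supported at $b$. Hence $i_{b\sharp}\to i_{b!}$ is an isomorphism on these generators, and so on all of $\cl{D}_b$.
\end{proof}

\subsection{The general case}
In this section, $M$ is arbitrary. We follow the induction of \cite[Proposition 2.1]{Tak24}. Its excision step is not needed on $\Bun_M$, since objects of $\cl{D}$ are supported on basic strata.

Let $M_1$ be a Levi subgroup of $G$. Every point of $\Par_{M_1}^\ssi$ over $U$ is of Langlands--Shahidi type for $M_1$, and its cuspidal support $M'\subset M_1$ is conjugate to $M$ in $G$. The points with a given cuspidal support form a closed set, namely the image of a finite map. Thus, the preimage of $U$ is a finite disjoint union of open subsets of types $M'$. This allows us to apply our results to $M_1$.

\begin{prop}\label{prop:indep}
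For a representation $A\in\cl{D}_b$, the isomorphism class of $\Eis_P(A)$ is independent of the parabolic subgroup $P$ with Levi subgroup $M$.
\end{prop}
\begin{proof}
Any two such parabolic subgroups are joined by a chain of adjacent ones. Adjacent subgroups $P$ and $P'$ lie in a parabolic subgroup $P_1$ whose Levi subgroup $M_1$ contains $M$ as a maximal Levi subgroup. The groups $P\cap M_1$ and $P'\cap M_1$ are opposite. We apply $\Eis_{P_1}$ to the isomorphism of Proposition \ref{prop:rank1} for $M_1$, and use associativity.
\end{proof}

\begin{thm}\label{thm:main}
Let $U\subset\Par_G^\ssi$ be of type $M$.
\begin{enumerate}
\item For every $b\in B(G)$, the maps $i_{b\sharp}\to i_{b!}\to i_{b*}$ are isomorphisms on $\cl{C}_b$, and $\cl{C}=\prod_b\cl{C}_b$.
\item The category $\cl{C}_b$ is generated under colimits and shifts by the parabolic inductions to $G_b(E)$ of the standard projectives of $\cl{D}_{b_M}$, where $b_M\in B(M)_\bas$ maps to $b$. In particular, $\cl{C}_b=0$ unless $b\in B(G)_M$.
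\end{enumerate}
\end{thm}
\begin{proof}
We argue by induction on the semisimple rank of $G$. The case $M=G$ is clear, so assume that $M\neq G$.

Let $b$ be non-basic and let $M_1$ be the centralizer of $\nu_b$. The induction hypothesis for $M_1$ gives (2) for $b$. Let $\Ind(\Pi)$ be one of the generators. By associativity and \eqref{eq:tri}, we have $i_{b\sharp}\Ind(\Pi)=\Eis_P(\Pi)$ and $i_{b!}\Ind(\Pi)=\Eis_{P'}(\Pi)$ for suitable $P$ and $P'$. By Proposition \ref{prop:indep}, $i_{b\sharp}\Ind(\Pi)$ is supported at $b$. Hence $i_{b\sharp}\cong i_{b!}$ on $\cl{C}_b$. The same holds trivially for basic $b$. Passing to right adjoints, we get $i_b^!\cong i_b^*$ on $\cl{C}$ for every $b$. Then, $i_{b'}^*i_{b*}\cong i_{b'}^!i_{b*}=0$ for $b'\neq b$, so $i_{b!}\cong i_{b*}$. The subcategories $\cl{C}_b$ are thus mutually orthogonal, and they generate $\cl{C}$. This proves (1).

It remains to prove (2) for basic $b$. Let $\cl{E}\subset\cl{C}$ be the localizing subcategory generated by all $\Eis_P(\cl{D})$. By Proposition \ref{prop:indep} and \eqref{eq:tri}, it is generated by the parabolic inductions appearing in (2), placed on their strata. So we must show that $\cl{E}=\cl{C}$. By Corollary \ref{cor:fil}, $\cl{E}$ is stable under every $T_{\cl{V}}$. By the induction hypothesis, it contains the non-basic factors $\cl{C}_{b'}$, and all objects induced from proper Levi subgroups on basic strata.

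First, let $\Lambda=\Qla$. Suppose that $\rho\in\cl{C}_b$ is an irreducible supercuspidal representation. By (1), it is right orthogonal to $\cl{E}$. So is $T_{\cl{A}}\rho$, since $\cl{A}$ is self-dual. Hence $T_{\cl{A}}\rho$ is supported on basic strata and is supercuspidal. Proposition \ref{prop:nosc} gives $\pi^*\rho=0$, which is absurd. By the Bernstein decomposition, $\cl{C}_b$ is then generated by properly induced representations, so it lies in $\cl{E}$.

Finally, let $\Lambda$ be integral and let $\cl{P}\in\cl{C}_b$ be a standard projective. By the previous case and compactness, $\cl{P}\otimes\Qla$ lies in the thick subcategory generated by finitely many objects $\Eis_P(\Pi_i)\otimes\Qla$. Call a stratum \emph{regular} if the centralizer of its Newton point is conjugate to $M$. Put $\cl{V}=\pi_*(t^N)$. By Corollary \ref{cor:fil}, $T_{\cl{V}}\Eis_P(\Pi_i)$ has a filtration with graded pieces $\Eis_P(T_{t_{Nw\lambda}}\Pi_i)$ for $w\in W(M)$. For $N\gg0$, these are all supported on regular strata. Fix such an $N$.

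Let $e$ be the projector of $T_{\cl{V}}\cl{P}$ onto its part supported on non-regular strata, which exists by (1). It vanishes after tensoring with $\Qla$. Since $\cl{O}$ is a summand of $\cl{V}^\vee\otimes\cl{V}$, there are maps
\[
\cl{P}\xrightarrow{\ u\ }T_{\cl{V}^\vee}T_{\cl{V}}\cl{P}\xrightarrow{\ v\ }\cl{P}
\]
with $vu=\id$. The endomorphism $v\circ T_{\cl{V}^\vee}(e)\circ u$ of $\cl{P}$ vanishes after tensoring with $\Qla$. As $\cl{P}$ is torsion-free, it is zero. Therefore, $\cl{P}$ is a retract of $T_{\cl{V}^\vee}$ applied to an object supported on regular strata. These strata are non-basic, so $\cl{P}\in\cl{E}$.
\end{proof}

Together with Lemma \ref{lem:spec}, this proves Theorem \ref{thm2:main}.

\begin{cor}\label{cor:rep}
Let $k$ be $\Qla$ or $\Fla$, with the above condition on $\ell$ in the second case. Let $b\in B(G)_\bas$ and let $\rho$ be an irreducible $k$-representation of $G_b(E)$ whose parameter $\varphi$ is of Langlands--Shahidi type with cuspidal support $M$. Then, $\rho$ is a quotient of $\Ind_{P}^{G_b}\sigma$, where $\sigma$ is an irreducible representation of a Levi subgroup $M_{b_M}(E)$. If the centralizer of $\varphi$ lies in $\wh{M}$, then $\rho\cong\Ind_P^{G_b}\sigma$.
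\end{cor}
\begin{proof}
By Theorem \ref{thm:main} (2) and second adjointness \cite{DHKM24}, the Jacquet module of $\rho$ along some $\ov{P}$ with Levi subgroup $M_{b_M}$ is nonzero. An irreducible subrepresentation $\sigma$ of it gives the first claim.

Suppose that the centralizer of $\varphi$ lies in $\wh{M}$. Then, the conjugates $w\sigma$ under the Weyl group of $M_{b_M}$ in $G_b$ have distinct parameters. By the geometric lemma, the Jacquet module of $I=\Ind_P^{G_b}\sigma$ along $P$ is the sum of these conjugates, each occurring once. Let $\rho'$ be an irreducible subquotient of $I$. By the first claim and the geometric lemma, its Jacquet module along $P$ is nonzero. So $\rho'$ embeds into some $\Ind_P^{G_b}w\sigma\cong\Ind_{w^{-1}P}^{G_b}\sigma$, which is isomorphic to $I$ by Proposition \ref{prop:indep}. Hence $\sigma$ occurs in the Jacquet module of every irreducible subquotient of $I$, and $I$ is irreducible.
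\end{proof}

\subsection{Relation to earlier approaches}
Splitting Hecke operators on Eisenstein series by the action of $W_E$, and transporting intertwining operators through this splitting, are ideas of Hamann \cite{Ham22} in the toral case. There, the isomorphism between parabolic inductions is an input from representation theory, and cleanness is deduced from it. In Proposition \ref{prop:rank1}, we first go in the other direction and obtain the isomorphism from the geometry. The torsor of Lemma \ref{lem:spec} replaces the separation of characters of $W_E$, and this removes the regularity condition. For $\GL_n$, the \'etale local structure of $\Par_G$ along this locus is also the starting point of \cite{Zou25}.

Lefschetz operators on the cohomology of local Shimura varieties were studied by Dat \cite{Dat14}. The identity \eqref{eq:omega} is modeled on the loop-equivariant derived Satake equivalence \cite{BF08}, with the class of the diagonal in place of the equivariant parameter. What is special to the Fargues--Fontaine curve is that $H^2(W_E,\Qla(1))$ records degrees of line bundles. This turns a class of degree $2$ into the operator $D$ of degree $0$.

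\end{document}
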